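# Two-sided heat kernel estimates for all nonnegative potentials and all domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Dirichlet heat kernel of $-\operatorname{div}(a\nabla)+V$ on an arbitrary open set, for an arbitrary Borel potential $V\ge0$, up to constants in the exponent. The estimate holds for all times and all pairs of points, with constants independent of the potential and the domain. The exponent is the sum of two Wiener series and a classical action with a capacitary effective potential. We deduce two-sided Green function estimates in the same generality, and matching heat kernel bounds for reverse Hölder potentials and for simply connected planar domains.

## 1. Introduction

### Known results

Bogdan and Szczypkowski [BS] give a general method for showing that a Schrödinger perturbation preserves Gaussian bounds. For absorbing potentials, exact comparability with the Gaussian kernel is characterized in [BDS]. Most potentials destroy Gaussian bounds, and the basic question is what replaces them. Zhang [Z] (see also the introduction of [CW1]) asked whether there is a global estimate for the heat kernel of $-\Delta+V$ that shows explicitly how it depends on $V$.

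The best answers known to me concern special classes.

- Matching global bounds are known for potentials comparable to radial profiles: confining ones [CW1, BK], those with power decay [CW2], and those of inverse-square type [IKO].
- Li and Yau [LY] obtain bounds in terms of the classical action, under conditions on the derivatives of $V$.
- For reverse Hölder potentials, Shen [Sh] and Mayboroda and Poggi [MP] prove matching bounds for the Green function. The heat kernel bounds of Kurata [K] and of Raich and Tinker [RT] do not match. For more general potentials, Poggi [P] proves upper bounds for the Green function using the landscape function.
- For $V=0$, sharp Dirichlet heat kernel bounds are known under geometric assumptions such as inner uniformity [GS].

We answer Zhang's question for every $V\ge0$ and every open set.

### The main theorem

Let $d\ge1$, and let $a$ be a measurable symmetric matrix field on $\mathbb R^d$ with $\Lambda^{-1}I\le a\le\Lambda I$. Let $g$ be the heat kernel of $\mathcal L=\operatorname{div}(a\nabla)$, and let $X$ be its diffusion. Let $\Omega\subset\mathbb R^d$ be open and $V:\mathbb R^d\to[0,\infty]$ be Borel. The Dirichlet heat kernel of $-\mathcal L+V$ is
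$$p(t,x,y)=g(t,x,y)\,\mathbb E^t_{x,y}\Big[e^{-\int_0^tV(X_s)ds};\ X_{[0,t]}\subset\Omega\Big],\tag{1.1}$$
where $\mathbb E^t_{x,y}$ is the expectation for the bridge. This kernel is symmetric and satisfies the Chapman–Kolmogorov equation pointwise.

For a ball $B=B(x,r)$ we use the normalized capacity of Dal Maso and Mosco [DM],
$$\kappa(x,r)=r^{2-d}\inf_u\Big\{\int_{2B}|\nabla u|^2+\int_BV(1-u)^2\Big\}.$$
The infimum is over $u\in H_0^1(2B)$ such that $u=1$ a.e. on $B\cap U$ for some neighbourhood $U$ of $\mathbb R^d\setminus\Omega$. We put $\infty\cdot0=0$.

A radius is *dyadic* if it belongs to $2^{\mathbb Z}$. **All sums over radii run over dyadic radii.** For $\varepsilon>0$ define
$$W(x,R)=\sum_{r\le R}\kappa(x,r),\qquad m(x)=\sup\{1/r:\ r\text{ dyadic},\ \kappa(x,r)>\varepsilon\},$$
with $\sup\emptyset=0$. Finally, put
$$S(t,x,y)=\inf_\gamma\int_0^t\big(|\dot\gamma|^2+m(\gamma)^2\big)ds,$$
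$$A(t,x,y)=W(x,\sqrt t)+W(y,\sqrt t)+S(t,x,y).$$
The infimum is over absolutely continuous paths in $\mathbb R^d$ with $\gamma(0)=x$ and $\gamma(t)=y$. None of these quantities depends on $a$.

**Theorem 1.** *There is $\varepsilon_0=\varepsilon_0(d,\Lambda)>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$, then for all $t>0$ and $x,y\in\Omega$,*
$$c\,t^{-d/2}e^{-CA(t,x,y)}\le p(t,x,y)\le C\,t^{-d/2}e^{-cA(t,x,y)}.\tag{1.2}$$
*The constants $c,C>0$ depend only on $d,\Lambda,\varepsilon$. In particular, $p=0$ exactly when $A=\infty$.*

**Theorem 2.** *Let $d\ge3$, $0<\varepsilon\le\varepsilon_0$ and $G=\int_0^\infty p\,dt$. For distinct $x,y\in\Omega$ put*
$$A_0=W(x,|x-y|)+W(y,|x-y|)+\inf_\gamma\int_\gamma m,$$
*where $\gamma$ runs over rectifiable curves from $x$ to $y$ and the integral is with respect to arclength. Then, with constants depending only on $d,\Lambda,\varepsilon$,*
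$$c\,|x-y|^{2-d}e^{-CA_0}\le G(x,y)\le C\,|x-y|^{2-d}e^{-cA_0}.$$

This extends Shen's estimate to arbitrary nonnegative potentials and arbitrary domains.

### Consequences

In two classical settings the capacities disappear from the formula.

**Corollary 3.** *In each of the following cases, (1.2) holds with $A$ replaced by $\inf_\gamma\int_0^t(|\dot\gamma|^2+\tilde m(\gamma)^2)ds$, taken over paths in $\Omega$ from $x$ to $y$. The constants also depend on those in the hypothesis.*

*(a) $\Omega=\mathbb R^d$, and $V\not\equiv0$ belongs to the reverse Hölder class $RH_\nu$ with $\nu>\max(1,d/2)$. Here*
$$1/\tilde m(x)=\sup\Big\{r:\ r^{2-d}\int_{B(x,r)}V\le1\Big\}.$$
*This covers all nonzero nonnegative polynomials.*

*(b) $V=0$, $\Omega\ne\mathbb R^d$, and the capacity density condition $\inf_{\xi\in\partial\Omega,\,r>0}\kappa(\xi,r)>0$ holds. Here $\tilde m=1/\operatorname{dist}(\cdot,\partial\Omega)$. This covers all simply connected proper subdomains of the plane.*

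**Corollary 4 (stability).** *Let $p'$ be the kernel on the same $\Omega$ for coefficients $\Lambda^{-1}I\le a'\le\Lambda I$ and a potential $\Lambda^{-1}V\le V'\le\Lambda V$. Then, with constants depending only on $d,\Lambda$,*
$$c\,(t^{d/2}p)^{C}\le t^{d/2}p'\le C\,(t^{d/2}p)^{c}.$$

For a Borel function $q(s,z)\ge0$, define $p^q$ by inserting $\exp\int_0^tq(s,X_s)ds$ into the expectation in (1.1). Write $g^q$ for this kernel when $V=0$ and $\Omega=\mathbb R^d$.

**Corollary 5 (signed potentials).** *If $g^{2q}(t,x,y)\le\Gamma(t)\,t^{-d/2}$ for all $x,y$, then*
$$c\,t^{-d/2}e^{-CA}\le p^q(t,x,y)\le C\,\Gamma(t)^{1/2}\,t^{-d/2}e^{-cA}.$$

By [BS, Theorem 1.4 and Section 4], the hypothesis holds with $\Gamma(t)=C_qe^{C_qt}$ when $q$ is in the parabolic Kato class. So on bounded time intervals we get matching bounds for every real potential whose negative part is in the Kato class.

As in Aronson's estimate, the constants in the two exponents differ. Boundary factors are therefore determined only up to a power, and results such as [GS, IKO] are finer within their classes. The Wiener series cannot be omitted. For $d\ge3$ and $V=b|x|^{-2}$ with small $b>0$, one has $m\equiv0$, and the power decay of the kernel at the origin comes entirely from $W$.

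### Method

The function $m$ is a pointwise relative of the capacitary radius of Maz'ya and Shubin [MS] and of the Fefferman–Phong–Shen function. The difficulty is that it does not vary slowly. It can be huge near a tiny obstacle and zero a short distance away. Standard arguments then lose a constant factor at every intermediate scale, which is too much.

For the upper bound we use the exponential weights of Agmon and Davies. The new step is a weighted mean value inequality (Proposition 10), proved by a De Giorgi-type iteration, which loses only one constant across any run of scales with small capacity. For the lower bound, the new step is a chain of balls with controlled cost, obtained from the Hex theorem (Proposition 12).

Below, $c,C$ depend only on $d,\Lambda$. In Sections 3, 4 and 6 they may also depend on $\varepsilon$. We write $P_t$ and $P_t^V$ for the operators with kernels $g$ and $p$, $\tau_B$ for the exit time from $B$, and $\operatorname{av}_B$ for the average over $B$.

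## 2. Capacity and killing

We use the following classical facts about $\mathcal L$; see [Ar, St].

- The kernel $g$ is continuous, and $ct^{-d/2}e^{-C|x-y|^2/t}\le g\le Ct^{-d/2}e^{-c|x-y|^2/t}$.
- $\mathbb P_x(\tau_{B(x,r)}\le t)\le Ce^{-cr^2/t}$.
- Nonnegative $\mathcal L$-harmonic functions satisfy the scale-invariant Harnack inequality.
- If $B$ has radius $r$, the Green function of $2B$ satisfies $G_{2B}\ge cr^{2-d}$ on $\bar B\times\bar B$ and $\int G_{2B}(z,w)dz\le Cr^2$.

Testing with a cutoff function gives $\kappa\le C$. Hence
$$W(x,R)\le W(x,r)+C_*\big(1+\log_+(R/r)\big).\tag{2.1}$$
Multiplying a test function by a cutoff and using $\int u^2\le Cr^2\int|\nabla u|^2$ gives
$$\kappa(x',r')\le C_b\,\kappa(x,r)\quad\text{if }B(x',r')\subset B(x,r)\text{ and }r\le br'.\tag{2.2}$$

The *bounded case* means that $\Omega=\mathbb R^d$ and $V$ is bounded. In this case $\kappa(x,r)\le C\|V\|_\infty r^2$, so $m$ is bounded and $W$ is finite. One may restrict to test functions with $0\le u\le1$, so continuity of translations in $L^1$ shows that $\kappa(\cdot,r)$ is continuous. Thus $m$ is lower semicontinuous.

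We pass to the general case by two approximations.

**(A1)** If $\Omega=\mathbb R^d$, the capacities of $V\wedge n$ increase to that of $V$. Indeed, the minimizers are bounded in $H_0^1(2B)$. Take a subsequence converging weakly and a.e., and apply Fatou's lemma.

**(A2)** Let $U_n=\{\operatorname{dist}(\cdot,\mathbb R^d\setminus\Omega)<1/n\}$. Consider the potential $V+\infty\cdot1_{U_n}$ on all of $\mathbb R^d$, with capacity $\kappa^{(n)}$ and kernel $p^{(n)}$. Then $\kappa^{(n)}\downarrow\kappa$ by compactness of $\bar B$. Also $p^{(n)}\uparrow p$. This is because a path that leaves $\Omega$ spends positive time in every $U_n$, while a compact path in $\Omega$ misses $U_n$ for large $n$.

In particular, $\kappa(\cdot,r)$ and $m$ are always Borel. Put
$$M_{s,s'}=e^{-\int_s^{s'}V(X)}\,1_{\{X_{[s,s')}\subset\Omega\}},\qquad k_B(z)=\mathbb E_z[1-M_{0,\tau_B}].$$
In the bounded case also put
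$$u_B(z)=\mathbb E_z\Big[1-\exp\Big(-\int_0^{\tau_{2B}}(V1_B)(X_s)ds\Big)\Big].$$
The next two lemmas are estimates of the classical Wiener–Maz'ya type; compare [DM].

**Lemma 6.** *Let $B=B(x,r)$ and $\kappa=\kappa(x,r)$. In the bounded case,*
$$\int|\nabla u_B|^2\le Cr^{d-2}\kappa,\qquad\int u_B\le Cr^d\kappa,\qquad u_B\ge c_0\kappa\ \text{ on }\bar B.$$
*In all cases, $\operatorname{av}_Bk_B\le C\kappa$.*

*Proof.* Let $u=u_B$. Duhamel's formula gives $u=G_{2B}(V1_B(1-u))$. So $u\in H_0^1(2B)$ solves $-\mathcal Lu=V1_B(1-u)$, and it minimizes $\int a\nabla u\cdot\nabla u+\int_BV(1-u)^2$. Testing the equation with $u$ shows that this minimum equals $\int_BV(1-u)$. By ellipticity it is comparable to $r^{d-2}\kappa$. The three estimates now follow from the bounds on $G_{2B}$.

In the bounded case $k_B\le u_B$, which gives the last assertion. It extends to all $V$ with $\Omega=\mathbb R^d$ by monotone convergence. It extends to all $\Omega$ by (A2), since $k_B\le k_B^{(n)}$. ∎

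**Lemma 7.** *(a) For dyadic $r\le R$,*
$$\operatorname{av}_{B(x,r)}k_{B(x,R)}\le C\sum_{r\le s\le R}\kappa(x,s).$$
*If $x\in\Omega$, then also $k_{B(x,R)}(x)\le CW(x,R)$.*

*(b) In the bounded case, $p(t,x,y)\le Ct^{-d/2}e^{-c(W(x,\sqrt t)+W(y,\sqrt t))}$.*

*Proof.* Write $\tau_s=\tau_{B(x,s)}$.

(a) The function $h_s(z)=\mathbb E_z[1-M_{\tau_{s/2},\tau_s}]$ is $\mathcal L$-harmonic in $B(x,s/2)$ and is at most $k_{B(x,s)}$. By Lemma 6, its average over $B(x,s/2)$ is at most $C\kappa(x,s)$. By Harnack's inequality, $h_s\le C\kappa(x,s)$ on $B(x,s/4)$.

Now use $1-\prod b_i\le\sum(1-b_i)$ for $b_i\in[0,1]$. It gives $k_{B(x,R)}\le k_{B(x,r)}+\sum_{r<s\le R}h_s$ on $B(x,r)$. For $x\in\Omega$ it gives $k_{B(x,R)}(x)\le\sum_{s\le R}h_s(x)$, since $\tau_s\downarrow0$ $\mathbb P_x$-a.s. as $s\downarrow0$. Both claims follow.

(b) Lemma 6 and the strong Markov property give
$$\mathbb E_xM_{0,\tau_{2r}}\le\prod_{s\le r}(1-c_0\kappa(x,s))\le e^{-c_0W(x,r)}.$$
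Since $\mathbb P_x(\tau_{2r}>t)\le C(r/\sqrt t)^d$, we get
$$P_t^V1(x)\le e^{-c_0W(x,r)}+C(r/\sqrt t)^d.$$
Take $r=\sqrt t\exp(-W(x,\sqrt t)/(2C_*))$. By (2.1), $P_t^V1(x)\le Ce^{-cW(x,\sqrt t)}$. Finally, $p(t,x,y)\le Ct^{-d/2}P^V_{t/2}1(x)$, and likewise with $y$ in place of $x$. Take the geometric mean and use (2.1). ∎

## 3. A Hardy inequality

Inequalities of the following type go back to Fefferman and Phong, Shen, and Ancona. Versions with capacitary and absorption-time weights are proved in the recent preprint [CT], in connection with a problem of Maz'ya. We claim no novelty for the lemma, but give a short proof of the form we need.

**Lemma 8.** *In the bounded case, $\int m^2f^2\le C\int(|\nabla f|^2+Vf^2)$ for all $f\in H^1(\mathbb R^d)$.*

*Proof.* The statement does not involve $a$, so take $\mathcal L=\Delta$. We may assume $f\ge0$.

Suppose $\kappa(z,r)>\varepsilon$. Let $B=B(z,r)$ and $T=K_0r^2$ with $K_0\ge1$. Let $p^B$ be the heat kernel for the potential $V1_B$. The Markov property at time $T$ gives
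$$u_B(z)\le\int_0^T\!\!\int_Bp^B(s,z,\xi)V(\xi)\,d\xi\,ds+P_Tu_B(z).$$
By Lemma 6, the left side is at least $c_0\kappa(z,r)$, and the last term is at most $CK_0^{-d/2}\kappa(z,r)$. Fix $K_0=K_0(d)$ so large that the double integral is at least $c_0\varepsilon/2$.

For $s\le T$ and $\xi\in B$, the explicit Gaussian formula gives $g(2T-s,\xi,w)\ge c\,g(T/2,z,w)$. By Duhamel's formula,
$$(g-p)(2T,z,w)\ge(g-p^B)(2T,z,w)\ge c\,g(T/2,z,w).$$
Thus $P_{T/2}f(z)\le C(P_{2T}f-P_{2T}^Vf)(z)$. Consequently, on the set $\{\kappa(\cdot,r)>\varepsilon\}$,
$$f\le|f-P_{T/2}f|+C|f-P_{2T}f|+C|f-P_{2T}^Vf|.$$
Square this, multiply by $r^{-2}$, integrate over that set, and sum over dyadic $r$. The left side dominates $\int m^2f^2$. On the right, use the spectral theorem and the bound
$$\sum_rr^{-2}(1-e^{-br^2\lambda})^2\le Cb\lambda\qquad(b,\lambda\ge0).\qquad∎$$

## 4. The upper bound

We work in the bounded case until Section 4.4. Any $\varepsilon>0$ is allowed here.

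### 4.1. Weighted energy estimates

Fix a dyadic $R$ and put
$$m_R=m+1/R,\qquad\mathcal E(f)=\int\big(a\nabla f\cdot\nabla f+(V+R^{-2})f^2\big).$$
By Lemma 8, there is $\beta=\beta(d,\Lambda,\varepsilon)\in(0,1)$ with
$$(\beta+2\Lambda\beta^2)\int m_R^2f^2\le\tfrac12\mathcal E(f).$$
A *weight* is a bounded Lipschitz function $\phi(s,z)$ such that $|\nabla\phi|\le\beta m_R$ and $\partial_s\phi\le\beta m_R^2$ a.e.

Let $v(s)=e^{-s/R^2}P_s^Vf$ with $0\le f\in L^2$. Let $\phi$ be a weight, let $\lambda\ge0$, and put $w=e^\phi(v-\lambda)_+$. For bounded Lipschitz $\eta$, put $\chi=\eta e^\phi$ and test the equation for $v$ with $\chi^2(v-\lambda)_+$. Using the identity
$$a\nabla h\cdot\nabla(\chi^2h)=a\nabla(\chi h)\cdot\nabla(\chi h)-h^2\,a\nabla\chi\cdot\nabla\chi$$
and the choice of $\beta$, we obtain
$$\frac d{ds}\int(\eta w)^2+\mathcal E(\eta w)\le\int\big(2|\eta\,\partial_s\eta|+4\Lambda|\nabla\eta|^2\big)w^2.\tag{4.1}$$
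Taking $\eta=1$ and $\lambda=0$ shows that
$$s\mapsto\|e^{\phi(s)}v(s)\|_{L^2}\ \text{ is nonincreasing.}\tag{4.2}$$

Fix $x$. For $r\le R$ put
$$Q_r=(R^2-r^2,R^2)\times B(x,r),\qquad[w]_r=(\operatorname{av}_{Q_r}w^2)^{1/2}.$$
Use a standard cutoff in (4.1), together with the parabolic Sobolev inequality
$$\iint|h|^{2+4/d}\le C\Big(\sup_s\int h^2\Big)^{2/d}\iint|\nabla h|^2.$$
This gives $\operatorname{av}_{Q_{r/2}}w^{2+4/d}\le C[w]_r^{2+4/d}$. By Hölder's inequality, there is $\delta=\delta(d,\Lambda)\in(0,2^{-d-1})$ such that
$$[w1_Z]_{r/2}\le\tfrac12[w]_r\quad\text{whenever }Z\subset Q_{r/2},\ |Z|\le\delta|Q_{r/2}|.\tag{4.3}$$

### 4.2. A mean value inequality

**Lemma 9.** *There are $\varepsilon',K_1>0$, depending only on $d,\Lambda,\varepsilon$, with the following property. Let $r_0\le R$ be dyadic, let $r_j=2^{-j}r_0$, and suppose $\kappa(x,2r_j)\le\varepsilon'$ for $0\le j\le J$. Then for each time-independent weight $\phi$ there is $b\in\mathbb R$ such that*
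$$\big|B(x,r_j)\cap\{|\phi-b|>4K_1\}\big|\le\tfrac\delta2|B(x,r_j)|,\qquad0\le j\le J.$$

*Proof.* Fix $j\le J$. Put $r=r_j$, $B=B(x,r)$, $u=u_{B(x,2r)}$ and
$$\psi=\big(1-u/(c_0\varepsilon)\big)_+.$$
For $\varepsilon'\le1$, Lemma 6 gives
$$\operatorname{av}_B(1-\psi)+r\operatorname{av}_B|\nabla\psi|\le C\sqrt{\varepsilon'}.$$

Let $z\in B$ and let $s$ be dyadic. If $r\le s\le r_0$, then (2.2) gives $\kappa(z,s)\le C\varepsilon'\le\varepsilon$ for small $\varepsilon'$. If $s<r$ and $\kappa(z,s)>\varepsilon$, then $u(z)\ge u_{B(z,s)}(z)\ge c_0\varepsilon$, so $\psi(z)=0$. Hence on $B\cap\{\psi>0\}$ we have $m\le1/r_0$, and so $|\nabla\phi|\le2/r_0$ a.e. there.

Let $b_j$ be a median of $\phi$ on $B$. For either choice of sign, put
$$F=\min\{1,\ 2^j(\phi-b_j)_\pm/K_1\}.$$
Then $\psi|\nabla F|\le2/(K_1r)$ on $B$, and $\psi F$ vanishes on at least half of $B$. The $L^1$ Poincaré inequality gives
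$$\operatorname{av}_BF\le\operatorname{av}_B(1-\psi)+Cr\operatorname{av}_B|\nabla(\psi F)|\le C\big(\sqrt{\varepsilon'}+1/K_1\big).$$
Choose $\varepsilon'$ and $K_1$ so that the right side is at most $\delta/4$. Then $|\phi-b_j|\le2^{-j}K_1$ outside a fraction $\delta/2$ of $B(x,r_j)$.

Since $\delta<2^{-d-1}$, the exceptional sets for $j$ and $j+1$ do not cover $B(x,r_{j+1})$. Thus $|b_j-b_{j+1}|\le\frac32\,2^{-j}K_1$, and so $|b_j-b_0|\le3K_1$. Take $b=b_0$. ∎

**Proposition 10.** *For every time-independent weight $\phi$,*
$$e^{\phi(x)}v(R^2,x)\le e^{C(1+W(x,R))}\,[e^\phi v]_R.$$

*Proof.* Put $w=e^\phi v$. We first show that, under the hypothesis of Lemma 9,
$$[w]_{r_J}\le C[w]_{r_0},\quad\text{with }C\text{ independent of }J.\tag{4.4}$$
By adding a constant to $\phi$ and rescaling $v$, we may assume $b=0$ and $[w]_{r_0}=1$. For a large constant $H\ge1$ put
$$\lambda_j=2H(1-2^{-j}),\qquad w_j=e^\phi(v-\lambda_j)_+,$$
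$$Z_j=Q_{r_{j+1}}\cap\big(\{|\phi|>4K_1\}\cup\{v>\lambda_{j+1}\}\big).$$

We prove by induction that $[w_j]_{r_j}\le2^{-j}$ for $j\le J$. This holds for $j=0$. Suppose it holds for some $j<J$. Where $|\phi|\le4K_1$ and $v>\lambda_{j+1}$, we have $w_j\ge e^{-4K_1}H2^{-j}$. Chebyshev's inequality and Lemma 9 give
$$|Z_j|\le\big(\delta/2+2^{d+2}e^{8K_1}H^{-2}\big)|Q_{r_{j+1}}|\le\delta|Q_{r_{j+1}}|,$$
once $H$ is fixed large enough. On $Q_{r_{j+1}}$ we have $w_{j+1}\le w_j1_{Z_j}$, so (4.3) completes the induction.

On $Q_{r_{j+1}}\setminus Z_j$ we have $w\le2He^{4K_1}$. Applying (4.3) to $w$ itself gives
$$[w]_{r_{j+1}}\le2He^{4K_1}+\tfrac12[w]_{r_j}.$$
Iterating proves (4.4).

Let $n$ be the number of dyadic $r\le R$ with $\kappa(x,2r)>\varepsilon'$. Then $n\le C(1+W(x,R))$. The other dyadic radii $r\le R$ form at most $n+1$ runs of consecutive scales, and (4.4) applies within each run. There are at most $2n$ steps $r\to r/2$ not contained in a run, and for these we use $[w]_{r/2}\le C[w]_r$. Hence $[w]_r\le C^{n+1}[w]_R$ for every dyadic $r\le R$. Let $r\to0$ and use the continuity of $w$. ∎

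### 4.3. The action

Let $d_R(x,z)=\inf_\gamma\int_\gamma m_R$, over rectifiable curves from $x$ to $z$. The function $D=d_R(x,\cdot)$ is Lipschitz, and differentiating along lines gives $|\nabla D|\le m_R$ a.e.

Apply Proposition 10 and (4.2) with $\phi=-\beta\min(D,n)$. This gives
$$P^V_{R^2}f(x)\le R^{-d/2}e^{C(1+W(x,R))}\|e^\phi f\|_{L^2}.$$
By duality, and letting $n\to\infty$,
$$\big\|e^{\beta d_R(x,\cdot)}p(R^2,x,\cdot)\big\|_{L^2}\le R^{-d/2}e^{C(1+W(x,R))}.\tag{4.5}$$

Now fix $t,x,y$, and define $E$ by $p(t,x,y)=C_0t^{-d/2}e^{-E}$. If the constant $C_0$ is large enough, Lemma 7(b) gives
$$E\ge4,\qquad W(x,\sqrt t)+W(y,\sqrt t)\le CE.\tag{4.6}$$
It remains to prove $S(t,x,y)\le CE$. Choose the dyadic $R$ with $E\le t/R^2<4E$.

Call $\mu\ge0$ *allowed* if $m^2\ge\mu$ on $\{D\le\mu t\}$. For such $\mu$ put
$$\phi(s,z)=\beta\max(D(z),\mu s),\qquad0\le s\le t.$$
Each $\min(\phi,n)$ is a weight, so (4.2) applies to $\phi$ by monotone convergence. Put $s_1=t-2R^2\ge t/2$. Using (4.2) with $f=p(R^2,x,\cdot)$, and then (4.5) and (4.6), we get
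$$\big\|e^{\phi(s_1,\cdot)}p(t-R^2,x,\cdot)\big\|_{L^2}\le R^{-d/2}e^{CE}.$$
Also $\phi(s_1,y)\le\phi(s_1,z)+\beta d_R(y,z)$. The Chapman–Kolmogorov equation, the Cauchy–Schwarz inequality and (4.5) at $y$ therefore give
$$e^{\phi(s_1,y)}p(t,x,y)\le R^{-d}e^{CE}\le t^{-d/2}(4E)^{d/2}e^{CE}.$$
By the definition of $E$, there is a constant $C_1$ such that
$$\max(D(y),\mu t)\le C_1E\quad\text{for every allowed }\mu.$$

Since $\mu=0$ is allowed, $D(y)\le C_1E$. The value $\mu=2C_1E/t$ cannot be allowed. So there is a point $z$ with
$$D(z)\le2C_1E,\qquad t\,m(z)^2\le2C_1E.$$
Consequently there is a curve $\gamma$ from $x$ through $z$ to $y$ with $\int_\gamma m_R\le CE$.

Traverse this curve with speed $m_R$. The action is at most $2\int_\gamma m_R\le CE$, and the duration is at most $R^2\int_\gamma m_R\le Ct$. Increase the speed by a constant factor so that the duration is at most $t$, and spend the remaining time at $z$. The resulting path has action at most $CE$.

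Together with (4.6), this gives $A\le CE$. That is the upper bound in the bounded case.

### 4.4. General potentials and domains

First let $\Omega=\mathbb R^d$, and use the subscript $n$ for the potential $V\wedge n$. By (A1), $W_n\uparrow W$ and $m_n\uparrow m$. We claim that $S_n\uparrow S$.

Clearly $S_n\le S$. Suppose $\lim S_n<\infty$. Almost minimizing paths are then bounded in $H^1(0,t)$, so a subsequence converges weakly and uniformly to a path $\gamma$. Each $m_k$ is lower semicontinuous, so
$$\int_0^t\big(|\dot\gamma|^2+m_k(\gamma)^2\big)ds\le\lim S_n\quad\text{for every }k.$$
Letting $k\to\infty$ proves the claim. Since $p\le p_n$, the upper bound follows.

For general $\Omega$, use (A2). Since $\kappa^{(n)}\ge\kappa$, we have $A^{(n)}\ge A$. Hence $p^{(n)}\le Ct^{-d/2}e^{-cA}$, and we let $n\to\infty$. ∎

## 5. The lower bound

Here $V$ and $\Omega$ are arbitrary. For $f\ge0$, we write "$f\succeq\alpha$ on $B(z,r)$" if $f\ge\alpha r^{-d}$ on at least three quarters of that ball, in measure.

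**Lemma 11.** *There are a dyadic $K\ge4$ and constants $\delta_1,c_1\in(0,1)$, depending only on $d,\Lambda$, such that the following holds. Let $r\le R$ be dyadic and $T\in[R^2,2R^2]$. Let $B'=B(z',r')$ with $|z'-z|\le2R$ and $R/2\le r'\le2R$.*

*(a) If $\sum_{r\le s\le KR}\kappa(z,s)\le\delta_1$ and $f\succeq\alpha$ on $B(z,r)$, then $P_T^Vf\succeq c_1\alpha$ on $B'$.*

*(b) If $z\in\Omega$ and $W(z,KR)\le\delta_1$, then $p(T,z,\cdot)\succeq c_1$ on $B'$.*

*Proof.* In (a), let $\sigma$ be normalized Lebesgue measure on $B(z,r)\cap\{f\ge\alpha r^{-d}\}$. In (b), let $\sigma$ be the unit mass at $z$. Put
$$p_\sigma=\int p(T,\xi,\cdot)\,\sigma(d\xi),\qquad g_\sigma=\int g(T,\xi,\cdot)\,\sigma(d\xi).$$
Then $p_\sigma\le g_\sigma$, and $g_\sigma\ge2c_2R^{-d}$ on $B(z,4R)\supset B'$ for some $c_2=c_2(d,\Lambda)>0$. With $B=B(z,KR)$, Lemma 7(a) gives
$$\int(g_\sigma-p_\sigma)\le\int\big(k_B(\xi)+\mathbb P_\xi(\tau_B\le T)\big)\sigma(d\xi)\le C\delta_1+Ce^{-cK^2}.$$
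The constants here do not depend on $K$. Take $K$ large and $\delta_1$ small. By Chebyshev's inequality, $p_\sigma\ge c_2R^{-d}$ on $B'$ outside a set of measure at most $\frac14|B(0,R/2)|$. This proves (b). It also proves (a), because there $P_T^Vf\ge c\alpha\,p_\sigma$. ∎

For dyadic $r$, call the ball $B(z,r)$ *good* if
$$\omega(z,r):=\sum_{r\le s\le Kr}\kappa(z,s)\le\delta_1,$$
and *bad* otherwise. If it is bad and $|z'-z|\le r$, then (2.2) gives $\kappa(z',2Kr)\ge c_3$ for some $c_3=c_3(d,\Lambda)>0$. We **define $\varepsilon_0=c_3/2$** and assume $\varepsilon\le\varepsilon_0$. Then
$$B(z,r)\text{ bad}\quad\Longrightarrow\quad m\ge\frac1{2Kr}\ \text{ on }\bar B(z,r).\tag{5.1}$$
Fix a dyadic $\theta<\min\{1/(2K),1/150\}$.

**Proposition 12.** *Let $\gamma$ be a rectifiable curve from $x\in\Omega$ to $z$. Let $R$ be dyadic with $m(z)\le1/R$, and let $N$ be a real number with $N\ge1+\int_\gamma(m+1/R)$. Then*
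$$p(NR^2,x,\cdot)\succeq e^{-C(N+W(x,R))}\quad\text{on }B(z,\theta R).$$

*Proof.* We may assume $W(x,R)<\infty$. Put $h=\theta R$. Parametrize $\gamma$ by arclength on $[0,L]$, and extend it by the value $z$ to $[0,nh]$, where $n=\lfloor L/h\rfloor+1$. Then
$$n\le2N/\theta,\qquad\int_0^{nh}m(\gamma(\sigma))\,d\sigma\le N.$$

**Step 1: there are few bad intervals.** The intervals of *generation* $k\ge0$ are the intervals $I=[ir,(i+1)r]\subset[0,nh]$ with $r=2^{-k}h$ and $i$ an integer. Put $B_I=B(\gamma(ir),r)$, and call $I$ good or bad according as $B_I$ is.

By (5.1), $m\circ\gamma\ge1/(2K|I|)$ on a bad interval $I$. Summing a geometric series, we find that the number of bad intervals of all generations is
$$\int_0^{nh}\sum_{I\ni\sigma,\ I\text{ bad}}|I|^{-1}\,d\sigma\le4K\int_0^{nh}m(\gamma(\sigma))\,d\sigma\le4KN.$$
Since $m(z)<1/(2Kh)$, all intervals containing $nh$ are good, and so is the ball $B(z,h)$.

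Choose $k_*\ge1$ so large that all intervals of generation $k_*$ are good and $W(x,Kr_*)\le\delta_1$, where $r_*=2^{-k_*}h$.

**Step 2: a chain of good balls.** The closed tiles $I\times[|I|/2,|I|]$ of generations $0,\dots,k_*$ fill a rectangle. Call two intervals *adjacent* if their tiles meet. Each interval has at most eight neighbours. If $I$ and $I'$ are adjacent, their lengths differ by a factor of at most two, and the centres of $B_I$ and $B_{I'}$ are within distance $2|I|$.

The *column* is the set of intervals containing $0$. Call an interval *usable* if it is good and at least one of the following holds: it lies in the column, it has generation $0$, or it is adjacent to a bad interval. We claim that a chain of adjacent usable intervals joins $[0,r_*]$ to $[(n-1)h,nh]$.

We use the topological form of the Hex theorem (see [Ga]). Suppose a rectangle is the union of two closed sets, and its boundary is divided into four consecutive closed arcs. Then a component of the first set meets the first and third arcs, or a component of the second set meets the other two.

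Apply this to the unions of the usable and of the unusable tiles. Take the first and third arcs to be small arcs around the lower left and upper right corners. If the claim fails, a chain of unusable tiles joins the left or top side to the right or bottom side. Its first interval lies in the column or has generation $0$, so it must be bad. An unusable neighbour of a bad interval is bad, so the whole chain is bad. But all tiles on the right and bottom sides are good. This contradiction proves the claim.

Take such a usable chain without repetitions. The number of its intervals outside the column is at most
$$n+32KN\le N':=18N/\theta.$$

**Step 3: grouping the steps.** Call a step of the chain *ordinary* if its two intervals are not both in the column. There are at most $2N'$ ordinary steps.

Consider a step inside the column from generation $k$ to generation $k+1$. Since the chain starts in generation $k_*$, an earlier step goes from generation $k+1$ to generation $k$. That earlier step is ordinary, because the chain has no repetitions. Different column steps of this kind have different $k$, so there are at most $2N'$ of them.

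All remaining steps have the form $B(x,r)\to B(x,2r)$ with $\omega(x,r)\le\delta_1$. They form at most $4N'+1$ runs of consecutive steps. Split each run greedily into maximal blocks such that the sum of $\omega(x,r)$ over the starting radii in a block is at most $\delta_1$. Two consecutive blocks of a run have total sum greater than $\delta_1$. So the number of blocks is at most
$$4N'+1+\frac2{\delta_1}\sum_{r\le h}\omega(x,r)\le C(N+W(x,R)).$$

**Step 4: propagation.** By Lemma 11(b), $p(r_*^2,x,\cdot)\succeq c_1$ on $B(x,r_*)$. We carry this bound along the chain with Lemma 11(a). A step outside the blocks, starting from $B_I$, takes one application and time $|I|^2$. A whole block with starting radii $r,\dots,r''$ takes one application and time $(r'')^2$, because $\sum_{r\le s\le Kr''}\kappa(x,s)\le\delta_1$.

The total time used so far is at most
$$(4N'+3)h^2\le75\,\theta NR^2\le NR^2/2.$$
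Divide the rest of the time $NR^2$ into at most $N/\theta^2$ pieces with lengths in $[h^2,2h^2]$. Use the first piece to pass from the last ball of the chain to $B(z,h)$, and the others to stay on this good ball.

In all we have applied Lemma 11 at most $C(N+W(x,R))$ times, losing a factor $c_1$ each time. ∎

**Proof of the lower bound in Theorem 1.** We may assume $A<\infty$. Take a path $\gamma$ with action $S'\le S(t,x,y)+1$. Choose a dyadic $R$ such that $N=t/(2R^2)$ satisfies
$$8(1+S')\le N<32(1+S').$$
Some point $z$ of the path has $m(z)^2\le S'/t\le R^{-2}$. Moreover,
$$1+\int_\gamma(m+1/R)\le1+S'/2+\sqrt{2S'N}\le N.$$
Apply Proposition 12 to the arcs from $x$ to $z$ and from $y$ to $z$. The resulting lower bounds for $p(t/2,x,\cdot)$ and $p(t/2,y,\cdot)$ hold simultaneously on at least half of $B(z,\theta R)$. Hence
$$p(t,x,y)\ge cR^{-d}e^{-C(N+W(x,R)+W(y,R))}.$$
Since $R\le\sqrt t$, this is at least $ct^{-d/2}e^{-CA}$. ∎

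## 6. Proofs of the consequences

**Proof of Theorem 2.** Put $\rho=|x-y|$. We have $S\ge\rho^2/t$ and $S\ge2\inf_\gamma\int_\gamma m$. With (2.1), this gives $A_0+\rho^2/t\le C(1+A)$. Integrating (1.2) in $t$ proves the upper bound.

For the lower bound, let $\gamma:[0,L]\to\mathbb R^d$ be a unit-speed curve from $x$ to $y$ with $\ell:=1+\int_\gamma m<\infty$. Fix a large constant $J\ge4$. We choose a dyadic $R$ and points $z_1,z_2$ on the curve as follows.

If $L\le\rho e^{J\ell}$, take $R\in(L/(2\ell),L/\ell]$, and take $z_1=z_2$ with $m(z_1)\le\ell/L$.

Otherwise,
$$\int_0^{\rho e^{J\ell}}\big(m(\gamma(\sigma))+m(\gamma(L-\sigma))\big)d\sigma\le2\ell<\int_0^{\rho e^{J\ell}}\frac{2\,d\sigma}{J(\sigma+\rho)}.$$
So the first integrand is smaller than the second at some $\sigma\le\rho e^{J\ell}$. Take $z_1=\gamma(\sigma)$, $z_2=\gamma(L-\sigma)$ and $R\in(J(\sigma+\rho)/4,\,J(\sigma+\rho)/2]$.

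In both cases,
$$m(z_i)\le1/R,\qquad|z_1-z_2|\le8R/J,\qquad R\le J\rho e^{J\ell},$$
and the arcs from $x$ to $z_1$ and from $y$ to $z_2$ have length at most $2\ell R$. For large $J$, the union of the two balls $B(z_i,\theta R)$ has measure at most $\frac54|B(0,\theta R)|$. So two sets that fill three quarters of these balls overlap in measure at least $cR^d$.

Proposition 12 therefore gives, for all $N\in[3\ell,4\ell]$,
$$p(2NR^2,x,y)\ge cR^{-d}e^{-C(\ell+W(x,R)+W(y,R))}.$$
Integrate over these times, and use $R\le J\rho e^{J\ell}$ and (2.1). We obtain
$$G(x,y)\ge c\rho^{2-d}e^{-C(\ell+W(x,\rho)+W(y,\rho))}.$$
Optimizing over $\gamma$ finishes the proof. ∎

**Proof of Corollary 3.** Here constants may also depend on those in the hypothesis, and $\asymp$ denotes comparability. We first check that, for small enough $\varepsilon$ and all $x\in\Omega$,
$$m(x)\asymp\tilde m(x),\qquad W(x,1/\tilde m(x))\le C,\qquad\tilde m\asymp\tilde m(x)\ \text{ on }\bar B\big(x,\tfrac1{2\tilde m(x)}\big).\tag{6.1}$$

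In case (b), put $r_x=\operatorname{dist}(x,\partial\Omega)$. Then $\kappa(x,r)=0$ for $r<r_x$, and (2.2) gives $\kappa(x,r)\ge c$ for $r\ge2r_x$. This implies (6.1). In particular, paths of finite action that start in $\Omega$ cannot reach $\partial\Omega$.

In case (a), put $\Psi(x,r)=r^{2-d}\int_{B(x,r)}V$. The Hölder and reverse Hölder inequalities give
$$\Psi(x,r)\le C(r/R)^{2-d/\nu}\,\Psi(x,R),\qquad r\le R.\tag{6.2}$$
They also show that $V\ge\frac12\operatorname{av}_BV$ on a fixed fraction of every ball $B$. Combining this with $\int|\nabla u|^2\ge cr^{-2}\int u^2$ gives the first inequality in
$$c\min(1,\Psi)\le\kappa\le\Psi.$$
The second follows by taking $u=0$. Since $\Psi(x,1/\tilde m(x))=1$, these inequalities and (6.2) give the first two claims in (6.1). The third follows from (6.2) and the doubling property of reverse Hölder weights.

By (6.1), the actions for $m$ and $\tilde m$ are comparable. It remains to show that $W(x,\sqrt t)\le C(1+S)$; the same then holds at $y$ by symmetry.

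Take a path with action $S'<\infty$, and a point $z$ on it with $t\,m(z)^2\le S'$. Starting from $x_0=x$, cut the path at its successive exit points $x_{i+1}$ from the balls $B(x_i,1/(2\tilde m(x_i)))$. Each complete piece contributes at least $c$ to $\int_\gamma m\le S'$, and $\tilde m$ changes by a bounded factor along each piece. Thus $\tilde m(x)\le e^{C(1+S')}\tilde m(z)$. By (2.1) and (6.1),
$$W(x,\sqrt t)\le C+C\log_+\big(\sqrt t\,\tilde m(x)\big)\le C(1+S').\qquad∎$$

**Proof of Corollary 4.** We have $\kappa'\ge\kappa/\Lambda$. Compute $A$ with threshold $\varepsilon_0$ and $A'$ with threshold $\varepsilon_0/\Lambda$. Then $A'\ge A/\Lambda$. The upper bound for $p'$ and the lower bound for $p$ give the second inequality. The first follows by exchanging $p$ and $p'$. ∎

**Proof of Corollary 5.** The functional inside the expectation in (1.1) takes values in $[0,1]$. The Cauchy–Schwarz inequality therefore gives $p\le p^q\le(p\,g^{2q})^{1/2}$. Now apply Theorem 1. ∎
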